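# Convergence and divergence of the third integral in generalized Hénon–Heiles Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Hamiltonian $H=\frac12(\dot x^2+\dot y^2+x^2+y^2)+\epsilon(xy^2+\alpha x^3)$ and ask for which $\alpha$ its formal third integral converges. For real $\alpha$ outside $[2/3,1]$ we give the complete answer: an analytic integral independent of the energy exists near the origin only for $\alpha=1/3$ and $\alpha=2$. For all other such $\alpha$, every nontrivial formal integral diverges almost everywhere, however small $\epsilon\ne0$ is. We also treat every cubic perturbation with three real invariant lines. Unless such a potential is separable, no nontrivial formal integral is even the Taylor series of a smooth integral. The proofs follow a family of resonant tori from the origin to the escape region and use no numerical calculations.

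## 1. Introduction

The third integral of galactic dynamics [1] is a formal series

$$\Phi=\Phi_0+\epsilon\Phi_1+\epsilon^2\Phi_2+\dots, \tag{1}$$

where $\Phi_k$ is a homogeneous polynomial of degree $k+\deg\Phi_0$ in the positions and velocities. We are concerned with the resonant Hamiltonians

$$H=\tfrac12(\dot x^2+\dot y^2+x^2+y^2)+\epsilon H_1(x,y),\qquad \epsilon\neq0, \tag{2}$$

where $H_1$ is a real cubic form, and especially with the family

$$H_1=xy^2+\alpha x^3. \tag{3}$$

This family contains the Hénon–Heiles system [2] ($\alpha=-1/3$) and the system of [3] ($\alpha=0$). Gustavson's normal form [4] gives a series (1) to all orders. Recently Contopoulos, Tzemos and Zanias [5, 6] calculated the integral of (3) to second order as a function of $\alpha$. They found numerically that it describes the orbits well for small $\epsilon$ and fails for large $\epsilon$.

Such comparisons cannot decide whether the series converges for small $\epsilon$. A convergent normalization exists exactly when there is a second analytic integral near the origin [7]. Divergence is known to be typical [8, 9, 10], but these theorems do not apply to a prescribed Hamiltonian.

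The known non-integrability theorems for (3) do not decide the question either. Ito [11] reduced the possible integrable cases to $\alpha=1/3,\,2/3,\,2$, and $\alpha=2/3$ was excluded in [12]. These results concern integrals defined along a whole complex solution. The real results [13, 14] need the integral near the energy of a saddle. Poincaré's criterion, used in [15], concerns integrals whose differential is independent of $dH$ on certain periodic orbits, and a third integral need not have this property. Finally, obstructions in a truncated normal form, as in [16], cannot occur here, because every truncation is integrable.

In the present paper we study integrals defined in an arbitrarily small neighbourhood of the origin. By rescaling we set $\epsilon=1$. We call a formal integral *trivial* if it is a power series in $H$, and a smooth integral trivial if its Taylor series at the origin is trivial.

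**Theorem 1.** *Let $\alpha\in\mathbb R\setminus[2/3,1]$. The system (2), (3) has a nontrivial analytic integral near the origin if and only if $\alpha=1/3$ or $\alpha=2$.*

A line through the origin is *invariant* if the force on it is parallel to it. For (3) these lines are $y=0$ and $y=\pm\sqrt{2-3\alpha}\,x$. Thus the range $\alpha<2/3$ is part of a more general result.

**Theorem 2.** *Let $H_1$ be a cubic form with three distinct real invariant lines. Then (2) has a nontrivial $C^\infty$ integral near the origin if and only if a rotation brings $H_1$ to the separable form $ax^3+by^3$.*

**Corollary.** *In the non-integrable cases of Theorems 1 and 2, every nontrivial formal integral (1) diverges at almost every point of phase space, for every $\epsilon\ne0$. No normalizing transformation converges.*

Our starting point is the classical observation that an integral forces resonant tori to be filled with periodic orbits [8]. Moser [18] combined this observation with a global argument to prove divergence for particular polynomial maps. The analytic continuation of such tori in families of twist maps was studied in [19, 20]. We continue them through phase space, using their numbers of crossings with the invariant lines, and we apply the fact that a real analytic set has no boundary modulo 2 [21, 22]. The main difficulty is that the tori can end at an equilibrium with four real eigenvalues. It is there that the two integrable cases are singled out.

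In section 2 we derive a criterion for non-integrability. In section 3 we prove Theorem 2, and in section 4 we treat $\alpha>1$. In section 5 we complete the proofs of Theorem 1 and the Corollary. Section 6 contains our conclusions.

## 2. Resonant orbits in a system with a third integral

### 2.1. Straight-line orbits

We write the equations of motion as $\ddot q=-q+B(q)$, with $q=(x,y)$ and $B$ quadratic. We assume that there are three distinct real invariant lines $\ell_j=\{v_j=0\}$, where the $v_j$ are linear forms. Each gives an invariant plane $\Pi_j=\{v_j=\dot v_j=0\}$ in phase space.

The quadratic form $v_j(B(q))$ is divisible by $v_j$. Hence along every orbit $v_j$ solves a linear equation

$$\ddot v+a_j(q(t))\,v=0,\qquad j=1,2,3, \tag{4}$$

where $a_j$ is affine and $a_j(0)=1$. In particular, the zeros of $v_j$ are simple unless the orbit lies in $\Pi_j$. With a suitable normalization of the $v_j$, the angular momentum $L=q\wedge\dot q$ satisfies

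$$\dot L=q\wedge B(q)=v_1v_2v_3. \tag{5}$$

Take an invariant line on which $H_1\not\equiv0$. After a rotation and a rescaling it is the line $Y=0$, and $H_1=-\frac13X^3-\frac\mu2XY^2-\frac c3Y^3$. Then

$$\ddot X=-X+X^2+\tfrac\mu2Y^2,\qquad \ddot Y=(\mu X-1+cY)Y, \tag{6}$$

and $H=E_X+E_Y$, where

$$E_X=\tfrac12\dot X^2+U(X),\quad U=\tfrac12X^2-\tfrac13X^3,\quad E_Y=\tfrac12\dot Y^2-\tfrac12(\mu X-1)Y^2-\tfrac c3Y^3 .$$

We call $\mu$ the *parameter* of the line. We have $\mu\neq1$, because the line is a simple root of $q\wedge B$. The equilibrium $X=1$, $Y=0$ is a saddle of the potential if $\mu<1$ and a local maximum if $\mu>1$.

For $0<e<1/6$ the line carries a periodic orbit $\gamma_e$ with $E_X=e$, on which $-1/2<X<1$. We write $w=(Y,\dot Y)$.

Up to section 2.3 we assume that $\ell_1$ has parameter $-2\le\mu<1$, and we use its coordinates. The positivity of the kinetic energy is not used there, nor is the coefficient of $Y^2$ in (6).

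### 2.2. The rotation number

Along $\gamma_e$, equation (4) for $j=1$ is

$$\mathcal Lv:=\ddot v+(1-\mu X)v=0. \tag{7}$$

This is a Lamé equation, whose stability transitions were studied in [23, 24]. Its rotation number $\rho(e)$ is half the mean number of zeros of a solution per period. It is continuous in $e$, and the trace of the monodromy is $2\cos2\pi\rho$ when $2\rho$ is not an integer [25].

**Lemma 1.** *There is $e_0>0$ such that on $(0,e_0)$ the function $\rho$ is analytic, $1<\rho<3/2$ and $\rho'>0$. None of these values is taken again on $[e_0,1/6)$.*

*Proof.* We first show that (7) never has a solution $v$ with the period of $\gamma_e$ and exactly two zeros per period. Since $X$ is even about a turning point, we may take $v$ odd or even. For every periodic $g$ we have $\oint v\,\mathcal Lg\,dt=0$.

If $v$ is odd, it has the sign of $\pm\dot X$. But

$$\mathcal L\dot X=(2-\mu)X\dot X,\qquad \mathcal L(X\dot X)=\big((5-\mu)X^2-3X\big)\dot X .$$

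These relations give $\oint X^2\dot Xv\,dt=0$, which is impossible.

If $v$ is even, we may assume that it has the sign of $X-X_*$, for some $X_*\in(-1/2,1)$. Put $M_k=\oint X^kv\,dt$. The choice $g=X^k$ gives

$$2ek(k-1)M_{k-2}+(1-k^2)M_k+\Big(\frac{k(2k+1)}3-\mu\Big)M_{k+1}=0 .$$

From $k=0,\dots,4$ we find

$$M_0=\mu M_1,\qquad M_2=0,\qquad M_5=-\frac{900\,e\,(2+\mu)}{(10-3\mu)(7-\mu)(12-\mu)}\,M_1 .$$

Now $0<\oint(X-X_*)v\,dt=(1-\mu X_*)M_1$ and $1-\mu X_*>0$. Hence $M_1>0$ and $M_5\le0$. On the other hand $M_5=\oint X^2(X^3-X_*^3)v\,dt>0$, a contradiction.

As $e\to1/6$ the orbit spends an unbounded time near $X=1$, where $1-\mu X>0$. Thus $\rho\to\infty$. If $\rho\le1$ somewhere, then at the largest such $e$ we have $\rho=1$ and trace $2$. This gives a solution of the kind just excluded. Therefore $\rho>1$ on $(0,1/6)$.

As $e\to0$ we have $\rho\to1$. The trace is analytic in $\sqrt e$ at $0$, equals $2$ there, and is less than $2$ for small $e>0$. Hence $\rho'>0$ on some interval $(0,e_1]$. Since the infimum of $\rho$ on $[e_1,1/6)$ exceeds $1$, a sufficiently small $e_0$ has the required properties. ∎

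We use coordinates $(h,w)$, with $h=H$, on the section $\Sigma=\{X=0,\ \dot X>0\}$ near $\Pi_1$. Let $f$ be the return map.

**Lemma 2.** *Suppose that there is a nontrivial smooth integral near the origin. Then there are arbitrarily small $e_*$ with $\rho(e_*)=m/n$ rational and the following property. Near $(e_*,0)$, the fixed points of $f^n$ with $w\ne0$ form a smooth surface, and each line $w=\mathrm{const}\neq0$ with $w$ small crosses it exactly once, transversally.*

*Proof.* On $\Pi_1$ the integral $F$ is a smooth function of $H$, by the Morse lemma and Whitney's theorem on even functions. Subtracting this function, we may assume that $F=0$ on $\Pi_1$. The Taylor series of $F$ at the origin is not zero, so $F$ is flat at no nearby point.

Let $k\ge1$ be the least order of vanishing of $F(h,\cdot)$ at $w=0$, for $h$ in a small interval $(0,e_0)$. Choose linear coordinates in the $w$-plane, analytic in $h$, in which the monodromy is the rotation by $2\pi\rho(h)$. In the corresponding polar coordinates $(s,\varphi)$,

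$$F=s^k\big(a(h,\varphi)+O(s)\big).$$

The function $a$ is invariant under this rotation, which is irrational for a dense set of $h$. Hence $a=a(h)$. We choose $e_*$ with $a(e_*)\ne0$ and $\rho(e_*)=m/n$.

The map $f^n$ changes $\varphi$, modulo $2\pi$, by the analytic function

$$\Theta(h,s,\varphi)=2\pi\big(n\rho(h)-m\big)+O(s).$$

Near $(e_*,0)$ the integral $F$ is strictly monotone in $s>0$. So $f^n$ preserves $s$ wherever it preserves $\varphi$, and its fixed points with $s>0$ are exactly the zeros of $\Theta$. Along a line $w=\mathrm{const}$ we have $d\Theta/dh=2\pi n\rho'+O(|w|)\ne0$. ∎

### 2.3. Continuation of the resonant tori

We fix such an $e_*$ and write $\gamma_*=\gamma_{e_*}$. Note that $m>n$.

Let $S$ be the set of points $z$ outside the three planes whose orbit has a period $T(z)$, not necessarily minimal, in which $v_1,v_2,v_3$ have exactly $2m,2n,2n$ zeros. We call a point of phase space *tame* if, in some neighbourhood of it, the points of $S$ have uniformly bounded orbits and periods. The tame points form an open set.

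**Lemma 3.** *Within the set of tame points, $S\cup\gamma_*$ is closed, and away from $\gamma_*$ the set $S$ is real analytic. If the point $\gamma_*\cap\Sigma$ is tame, then near it $S\cap\Sigma$ is the surface of Lemma 2.*

*Proof.* Let $z_i\in S$ tend to a tame point $z$. Along a subsequence $T(z_i)\to T$. We have $T>0$, because the coefficients of (4) are bounded and so the zeros are uniformly separated. After normalization, the functions $v_j$ converge to nonzero $T$-periodic solutions of (4) along the orbit of $z$, with $2m,2n,2n$ zeros.

The point $z$ is not the origin, where the three equations coincide. It is not in $\Pi_2$ or $\Pi_3$, since there $v_1$ is proportional to $v_3$ or $v_2$, whereas $m\ne n$. If $z\in\Pi_1$, its orbit is some $\gamma_e$, traversed $n$ times, and $\rho(e)=m/n$. By Lemma 1 it is $\gamma_*$. Otherwise $z\in S$ and $T=T(z)$. This proves closedness and the continuity of $T$.

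Let $\phi_t$ be the flow. Near a tame $z\in S$, the equation $\langle\phi_t(z')-z',\dot z\rangle=0$ defines an analytic function $t=\tilde T(z')$ with $\tilde T(z)=T(z)$. Simple zeros persist, so $S$ is locally given by the analytic equations $\phi_{\tilde T(z')}(z')=z'$. In the same way, near $\gamma_*$ the points of $S\cap\Sigma$ are the fixed points of $f^n$ with $w\ne0$. ∎

**Proposition.** *There is no closed curve with both of the following properties.*

1. *It consists of tame points and meets $S\cup\gamma_*$ only once, while running along the velocity axis $\Sigma\cap\Pi_1$.*
2. *It is contractible in an open set $O$ whose non-tame points lie on countably many orbits.*

*Proof.* We may take the curve smooth. Translate it by a small vector in the $w$-direction. By Lemmas 2 and 3 it now avoids $\gamma_*$ and crosses $S$ exactly once, transversally, at a point where $S$ is a smooth hypersurface. This property is stable under $C^1$-small changes.

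Span the curve by a smooth disc in $O$. The translations which make a disc meet a given orbit have measure zero in $\mathbb R^4$. So after a second small translation the disc consists of tame points and avoids $\gamma_*$. Approximate its parametrization in $C^1$ by a polynomial map.

The preimage of $S$ is then a proper closed analytic subset of a neighbourhood of the parameter disc. Its part in the disc is a finite graph. An analytic plane curve has an even number of half-branches at each point [22], so every interior vertex has even degree. There is exactly one boundary vertex, and it has degree one. This is impossible, since the sum of the degrees of a graph is even. ∎

Thus, to exclude a nontrivial integral, it is enough to construct a curve with properties 1 and 2.

### 2.4. The variational equation along a separatrix

Consider a line with parameter $\lambda>1$. Its separatrix is $X=1-\eta(t)$, where

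$$\eta=\tfrac32\operatorname{sech}^2(t/2),\qquad \ddot\eta=\eta-\eta^2,\qquad \dot\eta^2=\eta^2-\tfrac23\eta^3 .$$

The transverse equation along it is

$$\ddot v=(\kappa^2-\lambda\eta)v,\qquad \kappa=\sqrt{\lambda-1}. \tag{8}$$

Define $l>2$ by $l(l+1)=6\lambda$. The solution which decays as $t\to-\infty$ is

$$\chi=e^{\kappa t}\,{}_2F_1\big(-l,\,l+1;\,1+2\kappa;\,(1+e^{-t})^{-1}\big).$$

By Gauss's formula [26], $e^{-\kappa t}\chi\to b$ as $t\to+\infty$, where

$$b=\frac{\Gamma(1+2\kappa)\Gamma(2\kappa)}{\Gamma(1+2\kappa+l)\Gamma(2\kappa-l)} .$$

Hence (8) has a nonzero bounded solution exactly when $l-2\kappa\in\{0,1,2,\dots\}$. For $j=0,1,2$ the quantity $3[(l-j)^2-4\kappa^2]$ equals, respectively,

$$l^2-2l+12,\qquad (l-3)(l-5),\qquad (l-2)(l-12).$$

We draw two consequences.

**(a)** If $\lambda>2$ and (8) has a nonzero bounded solution, then $\lambda=5$ or $\lambda\ge26$.

**(b)** If $1<\lambda<2$, then (8) has no nonzero bounded solution, and

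$$\mathcal E(t):=\dot\chi^2-(\kappa^2-\lambda\eta)\chi^2<0\quad\text{for large }t. \tag{9}$$

Indeed, in case (b) we have $2<l<3$, so $1<l-2\kappa<2$ and $b>0$. If $\kappa\ge1/2$, then $\dot{\mathcal E}=\lambda\dot\eta\chi^2$ gives $\mathcal E\to-\infty$. If $\kappa<1/2$, the connection formula [26, 15.3.6] gives

$$\chi=be^{\kappa t}+ae^{-\kappa t}+O(e^{(\kappa-1)t}),\qquad a=\frac{\sin\pi l}{\sin2\pi\kappa}>0 .$$

This expansion may be differentiated, and $\mathcal E\to-4\kappa^2ab<0$.

## 3. Potentials with three real invariant lines

In this section we prove Theorem 2. In the separable case the energy of one oscillator is a nontrivial integral. We assume from now on that $H_1$ is not separable and that a nontrivial smooth integral exists.

### 3.1. Bounded orbits

Write $H_1=r^3g(\theta)$ in polar coordinates. The invariant lines correspond to the critical points of $g$, and their parameters are $\mu=1+g''/(3g)$. We take for $\ell_1$ a line on which $|g|$ is largest. Bernstein's inequality $|g''|\le9\max|g|$ gives $-2\le\mu<1$, so section 2 applies.

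Call an invariant line *exceptional* if $H_1$ vanishes on it or if it contains a local maximum of the potential $V$. There is at most one such line, for the following reasons.

- An invariant line with $H_1=0$ is a double root of $H_1$.
- A cubic polynomial cannot have two strict local maxima, as one sees on the line joining them.
- If there is a maximum, (6) with $\mu>1$ shows that $B(q)\ne0$ for $q\neq0$. So $H_1$ has no double root.

We number the lines so that only $\ell_3$ can be exceptional.

The virial identity reads

$$\frac{d^2}{dt^2}\frac{r^2}2=\frac52|\dot q|^2+\frac12r^2-3H .$$

Thus an orbit that is bounded for all time has $r^2\le6H$. Such orbits are uniformly bounded when their energies are bounded.

**Lemma 4.** *Let an orbit be bounded for $t\ge0$, and let each equation (4) along it have a nonzero solution with finitely many zeros for $t\ge0$. Then $V$ has a local maximum $P$, and this equilibrium belongs to the $\omega$-limit set of the orbit.*

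*Proof.* By Sturm's separation theorem each $v_j$ either vanishes identically or has a constant sign for large $t$. By (5), $L$ is eventually monotone, and so it is constant on the limit set. There $v_1v_2v_3=0$, and by analyticity every orbit of the limit set lies in one of the planes. Hence the limit set contains an equilibrium or a periodic straight-line orbit.

Along this limit orbit no nonzero solution of (4) can have two zeros. Otherwise the original equation would have solutions with two zeros at arbitrarily late times. This excludes the periodic straight-line orbits, the origin, and the equilibria with $\mu<1$. ∎

If $z$ is not tame, it is a limit of points of $S$ whose periods tend to infinity. Its orbit is then bounded, and the normalized $v_j$ converge to nonzero solutions of (4) with at most $2m$ zeros on $\mathbb R$. Therefore:

$$\text{the orbit of a non-tame point is bounded and accumulates at }P\text{ as }t\to\pm\infty. \tag{10}$$

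In particular $\Pi_1$, $\Pi_2$ and all unbounded orbits consist of tame points.

### 3.2. Potentials without a maximum

Choose a closed arc of directions from the positive direction of $\ell_1$ to a direction of $\ell_2$, not meeting $\ell_3$. We claim that an orbit which passes through $q=0$ with a large speed, in a direction of this arc, is unbounded.

Put $G=g(\theta)+L^2/(2r^5)$. Then

$$H=\tfrac12\dot r^2+\tfrac12r^2+r^3G,\qquad \dot G=-\frac{5L^2\dot r}{2r^6}.$$

Suppose that at some time $\dot r>0$, $G\le-\delta<0$ and $H>1/(54\delta^2)$. As long as $\dot r>0$, the function $G$ does not increase, and so $\frac12\dot r^2\ge H-1/(54\delta^2)$. Hence the orbit escapes.

Now let the initial velocity be $R^3\mathbf n$, with $\mathbf n$ a unit vector. The scaling $q=R^2\tilde q(Rt)$ preserves $G$. As $R\to\infty$ it leads to the problem $\tilde q''=B(\tilde q)$, $\tilde q(0)=0$, $\tilde q'(0)=\mathbf n$.

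Reversing time if necessary, we have $g(\mathbf n)\le0$. If $g(\mathbf n)=0$, the direction is not invariant, so $L\ne0$ for small $t>0$. Since $G(0^+)=g(\mathbf n)$, the limit orbit has $G<0$ and $\dot r>0$ at some small positive time. These inequalities persist for large $R$ and nearby $\mathbf n$. The claim follows by compactness of the arc.

Let $C$ be the boundary of a large circular sector over this arc, in the velocity plane $q=0$. Its sides lie in $\Pi_1$ and $\Pi_2$, and its circular part consists of points of unbounded orbits. So $C$ has property 1, whether or not $V$ has a maximum.

If $V$ has no maximum, all points are tame by (10). Then $C$ has property 2 with $O=\mathbb R^4$, and we have a contradiction. For the family (3) this settles $\alpha\le0$.

In the remaining cases $\ell_3$ contains a maximum $P$. For the rest of section 3 we use the coordinates (6) of $\ell_3$ and denote its parameter by $\lambda>1$. The energy of $P$ is $1/6$. If $\lambda=2$, the Hessian of $H_1$ is $-2XI+YN$, with $N$ a constant symmetric matrix. The rotation that diagonalizes $N$ then separates $H_1$. Hence $\lambda\ne2$.

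The variable $u=1-X$ satisfies

$$\ddot u=u-u^2-\tfrac\lambda2Y^2\le u. \tag{11}$$

Thus $u\ge0$ on bounded orbits. Moreover, if an orbit touches $u=0$ from the side $u\geq0$, then $\dot u=Y=0$ at that moment, and $H=1/6+\dot Y^2/2$.

### 3.3. A maximum with $\lambda>2$

We show that the non-tame points lie on countably many orbits. The curve $C$ then gives a contradiction again.

Let $K$ be the compact set of bounded orbits with energy $1/6$. On $K$ the function $u$ vanishes only at $P$. So $K\cap\{u\le\delta\}$ shrinks to $P$ as $\delta\to0$. Fix $\kappa'$ with $1<\kappa'<\kappa=\sqrt{\lambda-1}$. Then fix a small $\delta$ such that $\lambda X-1+cY\ge\kappa'^2$ on this set.

Suppose that an orbit of $K$ has $\dot u(0)=0$ and $u(0)=u_0$, with $u_0>0$ small. The energy relation gives $|\dot Y(0)|\ge u_0/2$. Reversing time if necessary, we have $Y\dot Y\ge0$ at $t=0$. By (11), $u\le u_0\cosh t$. Until the time at which $u_0\cosh t=\delta$ we therefore have

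$$|Y(t)|\ge\frac{u_0}{2\kappa'}\sinh\kappa't .$$

At that time the right side is of order $u_0^{1-\kappa'}$. For small $u_0$ this contradicts the compactness of $K$.

Hence there is a small $u_1>0$ such that $\dot u\ne0$ on $K\cap\{0<u<u_1\}$. An orbit of $K$ that enters this set with $\dot u<0$ stays in it, so it lies on the local stable manifold $W^s_{\rm loc}$ of $P$. By (10), every non-tame point other than $P$ is therefore homoclinic to $P$.

It remains to show that there are only countably many homoclinic orbits. The local invariant manifolds of $P$ are analytic. Let $\Gamma$ be an analytic circle in the local unstable manifold that meets each unstable orbit once. Let $\Gamma'$ be the open set of points having a neighbourhood in $\Gamma$ that the flow carries into $W^s_{\rm loc}$ at one common time. By the identity theorem, $z\in\Gamma'$ as soon as $z$ and a sequence of other points tending to $z$ reach $W^s_{\rm loc}$ at a common time. If the homoclinic orbits are uncountably many, $\Gamma'$ is thus not empty.

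Two points of $\Gamma$ lie in $\Pi_3$. One of them, $z_s$, is on the separatrix, and the other escapes. So a component $I$ of $\Gamma'\setminus\{z_s\}$ has an endpoint $z\ne z_s$, and $z\notin\Gamma'$.

The numbers of zeros of the $v_j$ are constant along $I$. Indeed the zeros are simple, and none occurs in the tails near $P$. There $v_1,v_2\ne0$, and a zero of $Y$ would make $|Y|$ grow instead of decay.

The orbit of $z$ lies in $K$, and by passing to the limit it satisfies the hypothesis of Lemma 4. So at some time it has $0<u<u_1$ and $\dot u<0$. The same holds, at the same time, for the nearby points of $I$. All these orbits are then on $W^s_{\rm loc}$, so $z\in\Gamma'$. This is a contradiction.

For the family (3) this settles $0<\alpha<1/3$.

### 3.4. A maximum with $1<\lambda<2$

Here we work in $O=\{H<1/6\}$, where all points are tame by (10). We leave the potential well along the unstable manifold of a periodic orbit close to the separatrix of $\ell_3$. The dynamics near such loops was studied in [27], but we derive directly what we need.

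**Lemma 5.** *For a suitable $e<1/6$, the orbit $\gamma_e\subset\Pi_3$ can be joined to each of the sets $\{X=1,\ Y>0\}$ and $\{X=1,\ Y<0\}$ by a path in its unstable manifold along which $X\le1$.*

*Proof.* Put $e=1/6-\delta^3$ and $R_\delta=\{H=e,\ X\le1,\ |w|\le\delta\}$. As $\delta\to0$ this set shrinks to the union of the separatrix and $P$.

Over this union the transverse equation has no nonzero bounded solution, by 2.4(b). By compactness, as in the theory of exponential dichotomies [28], there is $t_0$ such that for small $\delta$ every solution of (4) with $j=3$, along an orbit starting in $R_\delta$, satisfies

$$\max_{|t|\le t_0}|(v,\dot v)(t)|\ge2|(v,\dot v)(0)| .$$

This has three consequences.

- The orbit $\gamma_e$ is hyperbolic.
- No orbit with $Y\not\equiv0$ stays in $R_\delta$ for all time.
- If an orbit stays in $R_\delta$ for $t\le0$, then $\sup_{t\le0}|w|$ is attained in $[-t_0,0]$. Hence, with $C_0$ independent of $\delta$,

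$$\sup_{t\le0}|w(t)|\le C_0|w(0)|. \tag{12}$$

In $R_\delta$ the section $\{\dot X=0,\ X<0\}$ is transversal to the flow. Parametrize one branch of the unstable curve of $\gamma_e$ in this section as $z(\sigma)$, $\sigma>0$, so that the second return map multiplies $\sigma$ by a constant $\Lambda>1$. Let $(0,\sigma_*)$ be the largest interval on which $z(\sigma)$ can be continued with its backward orbit in $\{X<1,\ |w|<\delta\}$.

Since no orbit with $Y\not\equiv0$ stays in $R_\delta$ for ever, $\sigma_*$ is finite. For the same reason the travel time from $z(\sigma/\Lambda)$ to $z(\sigma)$ stays bounded as $\sigma\to\sigma_*$. So the curve continues through $\sigma_*$. The backward orbit of $z(\sigma_*)$ cannot touch $X=1$, because $H<1/6$. By maximality it reaches $|w|=\delta$. Thus (12) gives $|w(0)|\ge\delta/C_0$ at $z(\sigma_*)$.

Let $\delta\to0$, with any $\sigma\in(0,\sigma_*]$. By (12), every limit of $Y(t)/|w(0)|$ is a solution of (8) that is bounded for $t\le0$, and so it is a multiple of $\chi$. For small $\delta$ the sign of this multiple is constant along each branch, by continuity, and it is opposite on the two branches.

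Fix $t_1>0$ with $\mathcal E(t_1)<0$, using (9). For small $\delta$ the orbit of $z(\sigma_*)$ has $X<1$ on $[0,t_1]$. At $t_1$ it has $\dot X>0$ and $E_Y\le-c_1\delta^2$, where $c_1>0$ is fixed. Hence $E_X=e-E_Y>1/6$.

Since $\dot E_X=\frac\lambda2Y^2\dot X$, both $E_X$ and $X$ now increase until $X=1$. Meanwhile $E_Y<0$, so $Y$ cannot vanish. The two branches give the two signs of $Y$. ∎

The saddle on $\ell_1$ has $0<X<1$, by (6). Its energy is below $1/6$, because $V$ decreases along the segment from $P$ to it. Hence the ray of $\ell_1$ through this saddle lies in $\{V<1/6\}$ and reaches $X=1$ beyond the saddle, say with $Y>0$.

On a ray from $P$ we have $V-1/6=-a_0s^2+a_1s^3$, with $a_0>0$. So $\{V<1/6\}$ meets each such ray in an interval starting at $P$. By shrinking the velocities we see that $\{X=1,\ Y>0\}\cap O$ is connected and that $\{X\le1\}\cap O$ is contractible. The first of these sets contains no periodic point, by the remark after (11).

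We now form a closed curve in $\{X\le1\}\cap O$:

1. Go from the origin to $\gamma_e$ inside $\Pi_3$.
2. Follow the path of Lemma 5 to $\{X=1,\ Y>0\}$.
3. Move inside this set to the point of zero velocity on $\ell_1$.
4. Return inside $\Pi_1$, first along the ray and finally along the velocity axis, crossing the small orbit $\gamma_*$ once.

This curve has properties 1 and 2. The contradiction completes the proof of Theorem 2. For the family (3) this last case is $1/3<\alpha<2/3$.

## 4. Case $\alpha>1$

### 4.1. Another real form of the system

For $\alpha>1$ two invariant lines are imaginary. They become real after the substitution $X=-3\alpha x$, $y=iY/\sqrt{3\alpha}$. With $\mu=2/(3\alpha)\in(0,2/3)$ we obtain

$$\ddot X=-X+X^2-Y^2,\qquad \ddot Y=-(1-\mu X)Y. \tag{13}$$

The energy, multiplied by $9\alpha^2$, becomes

$$H=\tfrac12\dot X^2+U(X)-\tfrac1\mu\big(\dot Y^2+(1-\mu X)Y^2\big). \tag{14}$$

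An analytic integral of the original system extends to complex variables. Its real and imaginary parts give integrals of (13), and if both are trivial, so is the original integral. We therefore assume that (13) has a nontrivial integral and that $\alpha\ne2$.

The line $\ell_1=\{Y=0\}$ has parameter $\mu$, so section 2 applies. The other two lines are $Y=\pm kX$, with $k=\sqrt{1-\mu}$.

On $\ell_2=\{Y=kX\}$ the variable $\xi=\mu X$ obeys $\ddot\xi=-\xi+\xi^2$. The variational equations split into a tangential part and a part $\delta q=v(t)\,(2k,\mu)$, where

$$\ddot v=(\lambda\xi-1)v,\qquad \lambda=2/\mu-1=3\alpha-1. \tag{15}$$

Thus $\lambda>2$ and $\lambda\ne5$. From now on $\gamma_e$ denotes the periodic orbit $\xi_e(t)$ on $\ell_2$ with $\frac12\dot\xi^2+U(\xi)=e$. On it

$$H=6e\,h_P,\qquad h_P=U(1/\mu)=\frac{3\mu-2}{6\mu^3}<0 .$$

So the origin and all the $\gamma_e$ lie in $O=\{H>h_P\}$.

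By (14), no orbit in $O$ is tangent to the line $X=1/\mu$. We keep in $S$ only the orbits of $O$ that lie entirely in $X<1/\mu$. This condition holds near $\gamma_*$, and it is open and closed under convergence of periodic orbits in $O$. Hence Lemma 3 and the Proposition remain valid in $O$.

We show that every point of $O$ is now tame. Let $H$ range over a compact subset of $(h_P,\infty)$. On an orbit of $S$, the maximum of $X$ satisfies $U(X)\ge H$. Hence $1-\mu X$ has a uniform positive lower bound. Since $Y$ has $2m$ zeros, Sturm's comparison theorem bounds the period.

To bound the orbit, put $A=Y^2+\dot Y^2/(1-\mu X)$. Then $\dot A=\mu\dot X\dot Y^2/(1-\mu X)^2$, so $A$ attains its maximum at a local maximum of $X$. At that point $Y^2\ge X^2-X$, and

$$U(X)-H=(1/\mu-X)A\ge(1/\mu-X)(X^2-X).$$

As $X\to-\infty$ the two extreme members behave like $|X|^3/3$ and $|X|^3$. So this value of $X$ is bounded, and therefore $A$ is bounded. The relation $\frac12\dot X^2+U(X)=H+(1/\mu-X)A$ then bounds the whole orbit.

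### 4.2. Instability of the inclined orbits

Put $\delta=1/6-e$ and $\kappa=\sqrt{\lambda-1}>1$. Let $\xi_e$ have its minimum at $t=0$ and its maxima at $t=\pm\tau$. The period integral gives $\tau=\frac12\log(1/\delta)+O(1)$. Below, $C$ and $c$ denote positive constants independent of the small number $\delta$.

**Lemma 6.** *There is $\nu>\kappa/2$ such that, for small $\delta$, equation (15) along $\gamma_e$ has a solution with $v(\tau)\ge c$ and $|(v,\dot v)(t)|\le Ce^{\nu(t-\tau)}$ for all $t\le\tau$.*

*Proof.* The difference $d=\xi_e-(1-\eta)$ satisfies $\ddot d=(\xi_e-\eta)d$, with $|\xi_e-\eta+1|\le2$. Gronwall's inequality for $d^2+\dot d^2$ gives $|d|\le C\delta e^t$ for $t\ge0$.

Put $Q_\delta=\lambda(1-\xi_e)$ on $[0,\tau]$, $Q_\delta=0$ for $t>\tau$, and $Q_0=\lambda\eta$. For all $t\ge0$ we then have

$$0\le Q_\delta\le Ce^{-t},\qquad |Q_\delta-Q_0|\le C\delta e^t. \tag{16}$$

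By the first bound and the standard asymptotic theory [29], the equation $\ddot v=(\kappa^2-Q_\delta)v$ has solutions $\psi_\delta^\pm$ for which $e^{\mp\kappa t}(\psi_\delta^\pm,\dot\psi_\delta^\pm)$ is bounded and tends to $(1,\pm\kappa)$, uniformly in $\delta$. Also $\psi_\delta^-\to\psi:=\psi_0^-$ as $\delta\to0$.

We claim that

$$|\psi_\delta^-(0)\,\dot\psi_\delta^-(0)|\ge c\,\delta^{\,p}, \tag{17}$$

where $p=0$ if (8) has no nonzero bounded solution, and $p=1$ otherwise. In the first case $\psi$ is neither even nor odd, and (17) follows by continuity.

In the second case $\psi$ is even or odd, and $\kappa\ge5$ by 2.4(a). It is enough to show that the Wronskian

$$(\psi_\delta^-\dot\psi-\dot\psi_\delta^-\psi)(0)=-\int_0^\infty(Q_\delta-Q_0)\,\psi_\delta^-\psi\,dt$$

is exactly of order $\delta$. The quotient $(Q_\delta-Q_0)/\delta$ tends to a nonzero even solution of $\ddot\zeta=(1-2\eta)\zeta$. One checks by substitution that such a solution is a multiple of

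$$\zeta=t\dot\eta+2\eta-1-\frac3{5\eta}.$$

By (16) and dominated convergence we need only prove $\langle\zeta\rangle\ne0$, where $\langle\cdot\rangle$ is the mean over $\mathbb R$ with weight $\psi^2$.

Put $W=\kappa^2-\lambda\eta$. The function $\psi^2$ satisfies $(\psi^2)'''=4W(\psi^2)'+2\dot W\psi^2$. Integration by parts gives $\langle g'''-4Wg'-2\dot Wg\rangle=0$ for $g=t$ and for $g=\dot\eta/\eta^2$. These two relations read

$$\langle t\dot\eta+2\eta\rangle=\frac{2\kappa^2}\lambda,\qquad \Big\langle\frac1\eta\Big\rangle=\frac13+\frac{2\lambda}{4\kappa^2-1}.$$

Therefore

$$\langle\zeta\rangle=\frac{2(\lambda-1)(\lambda-5)}{\lambda(4\lambda-5)} .$$

This vanishes only in the integrable case $\lambda=5$, and (17) is proved.

Let $v_c,v_s$ be the even and odd solutions of (15), with $v_c(0)=\dot v_s(0)=1$. Their coefficients of $\psi^+_\delta$ are $-\dot\psi_\delta^-(0)/2\kappa$ and $\psi_\delta^-(0)/2\kappa$. Their coefficients of $\psi_\delta^-$ are bounded. The trace of the monodromy is $2(v_c\dot v_s+\dot v_cv_s)(\tau)$ [25]. Since $e^{-2\kappa\tau}=o(\delta)$, (17) gives a real multiplier $\Lambda$ with

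$$|\Lambda|\ge c\,e^{2(\kappa-p)\tau}. \tag{18}$$

Let $\mathbf v=(v,\dot v)$ be the corresponding Floquet solution, with $|\mathbf v(\tau)|=1$. On $[-\tau,0]$ we have $|\mathbf v(t)|\le Ce^{\kappa(t+\tau)}/|\Lambda|$. On $[0,\tau]$, expansion in $\psi_\delta^\pm$ gives $|\mathbf v(t)|\le C(e^{\kappa(t-\tau)}+|\mathbf v(0)|e^{-\kappa t})$. Together with (18) these bounds yield

$$|\mathbf v(t)|\le Ce^{(\kappa-2p)(t-\tau)}\qquad(|t|\le\tau).$$

The same expansion shows that $\dot v(\tau)/v(\tau)\to\kappa$. So $v(\tau)\ge c$ after a choice of sign.

Finally choose $\nu$ with $\kappa/2<\nu<\kappa-2p$. This is possible because $\kappa\ge5$ when $p=1$. By (18) we have $|\Lambda|\ge e^{2\nu\tau}$ for small $\delta$, so the estimate with exponent $\nu$ extends to all earlier periods. ∎

### 4.3. The closed curve

Fix $\kappa'$ with $\kappa<\kappa'<2\nu$. The coefficients of the two variational equations along $\gamma_e$ differ from $1$ and from $\kappa^2$ by functions whose $L^1$ norm over a period is bounded. The period tends to infinity as $\delta\to0$. Hence for small $\delta$ the propagator satisfies $\|\mathcal U(t,s)\|\le Ce^{\kappa'(t-s)}$ for $t\ge s$.

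Let $Z_1(t)$ be the variation given by Lemma 6, and let $N$ be the quadratic part of the vector field. Following Lyapunov's method, we determine a deviation $Z$ from $\gamma_e$ by

$$Z(t)=\sigma Z_1(t)+\int_{-\infty}^t\mathcal U(t,s)\,N(Z(s))\,ds,\qquad t\le\tau .$$

Use the norm $\sup e^{-\nu(t-\tau)}|Z(t)|$. Because $2\nu>\kappa'$, the integral is a quadratic operator that is bounded uniformly in $\delta$. The contraction principle gives solutions $Z=\sigma Z_1+O(\sigma^2)$, continuous in $\sigma\in[0,\sigma_0]$, with $\sigma_0$ independent of $\delta$.

These orbits are asymptotic to $\gamma_e$, so they lie in $O$ and not in $S$. At time $\tau$ they have

$$X=\xi_e(\tau)/\mu+2k\sigma v(\tau)+O(\sigma^2).$$

Since $\xi_e(\tau)\to1$, this exceeds $1/\mu$ if we fix a small $\sigma$ and then take $\delta$ small.

We can now form the closed curve:

1. Go from the origin to the point $t=\tau$ of $\gamma_e$, along $\ell_2$ with zero velocity.
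2. Increase $\sigma$ until $X$ first equals $1/\mu$. At that point $\dot X\ne0$.
3. Shrink $(Y,\dot Y)$ to zero. By (14) this does not decrease $H$.
4. Inside $\Pi_1\cap\{X\le1/\mu\}$, go to the velocity axis while avoiding $\gamma_*$ and the point $(X,\dot X)=(1/\mu,0)$. Then descend along the axis to the origin.

This curve has property 1 and lies in $O\cap\{X\le1/\mu\}$. Shrinking $(Y,\dot Y)$ retracts this set onto a closed half-plane with one boundary point removed, because $U(X)>h_P$ for $X<1/\mu$. Hence the set is contractible and property 2 holds.

This contradicts the Proposition. Thus for $\alpha>1$, $\alpha\ne2$, there is no nontrivial analytic integral.

## 5. Divergence of the formal integrals

*Proof of Theorem 1.* The two integrable cases are classical [17]. Their integrals are

$$\dot x\dot y+xy+x^2y+\tfrac13y^3\qquad(\alpha=1/3),$$

$$3(\dot y^2+y^2)+4\dot y(\dot xy-x\dot y)+4xy^2+4x^2y^2+y^4\qquad(\alpha=2).$$

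The Hessian matrices of a separable form at different points commute. For (3) this happens only when $\alpha=1/3$. So Theorem 2 gives the result for $\alpha<2/3$, and section 4 gives it for $\alpha>1$. ∎

*Proof of the Corollary.* By homogeneity we may take $\epsilon=1$. Suppose that (1) converges on a set of positive measure. Then its terms are uniformly bounded on a bounded set of positive measure. The multivariate Remez inequality [30] states that the maximum of a polynomial of degree $d$ on a ball is at most $C^d$ times its supremum on a fixed subset of positive measure. Hence the coefficients of $\Phi_k$ grow at most geometrically. So $\Phi$ is analytic near the origin, and therefore trivial.

If a normalizing transformation converged, the quadratic part of the normal form would be an analytic integral, and hence a function of $H$. Its flow is periodic, so the small straight-line orbits would have trivial transverse monodromy. This contradicts Lemma 1. ∎

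## 6. Conclusions

We have examined whether the formal integrals of resonant cubic Hamiltonians represent true integrals near the origin. Our results are as follows.

1. In the family $xy^2+\alpha x^3$ with $\alpha\notin[2/3,1]$, a convergent third integral exists exactly for $\alpha=1/3$ and $\alpha=2$. There are no other exceptional values in this range.
2. For all other $\alpha$ in this range, every continuation of the second-order integral of [5] to a formal integral (1) diverges almost everywhere, for every $\epsilon\ne0$.
3. For a general cubic perturbation with three real invariant lines, only the separable potentials have a nontrivial integral near the origin, even in the class $C^\infty$.
4. The interval $2/3\le\alpha\le1$ is not decided here. At $\alpha=2/3$ the three invariant lines coincide. For $2/3<\alpha\le1$ the inclined orbits of (13) no longer lie in the region $H>h_P$, on which section 4 depends. We expect divergence in this interval too, but we have not proved it.
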